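\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\bf Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\CLE}{\mathrm{CLE}}
\newcommand{\SLE}{\mathrm{SLE}}
\newcommand{\CR}{\mathrm{CR}}
\newcommand{\ch}{\mathfrak{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}

\title{Universality of critical planar Fortuin--Kasteleyn percolation\\ under weak local perturbations}
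\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $1<q<4$, and assume the conformal invariance conjecture for nearest-neighbor Fortuin--Kasteleyn (FK) percolation on $\Z^2$. We prove that its scaling limit is stable. Every sufficiently weak periodic finite-range perturbation that is invariant under rotation by $\pi/2$ has an edge weight at which its macroscopic clusters have the same scaling limit as those of the critical nearest-neighbor model. The perturbation need not be integrable, self-dual, monotone or planar. An example is the three-state Potts model with a weak ferromagnetic next-nearest-neighbor interaction. The key estimate goes one order beyond the mixing rate: after a multiple of the edge density is subtracted, a symmetric local observable feels boundary conditions at distance $R$ only at order $R^{-\beta}$, with $\beta>2$. We obtain it by classifying the scaling limits of local observables, and we deduce universality by a renormalization argument.
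\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{Critical FK percolation and universality}

FK percolation gives each cluster of a bond configuration a weight $q$. For integer $q$ it is the graphical representation of the $q$-state Potts model. On $\Z^2$, with $1\le q\le4$, it has a continuous transition at $p_c=\sqrt q/(1+\sqrt q)$~\cite{BDC12,DCST17}. The predicted scaling limit of its critical interfaces is the conformal loop ensemble $\CLE_\kappa$, where $\kappa=4\pi/\arccos(-\sqrt q/2)$. Convergence was proved for $q=2$ in~\cite{Smi10,CDHKS14,KS19,KS16} and for $q=4$ in~\cite{ADHLM26}, and it has been announced for the whole range in~\cite{OAI26}. By the scaling relations of Duminil-Copin and Manolescu~\cite{DCM22}, the thermal behavior of the model is governed by the mixing rate exponent. Liu, Wu and Zhuang~\cite{LWZ25} showed that conformal invariance gives this exponent the value $\iota=\frac{3\kappa}8-1$; see also~\cite{MR26}.

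These results concern one exactly solvable model. Their physical relevance rests on universality, the prediction that the scaling limit does not depend on the details of the interaction. Two methods have been successful in this direction. The star-triangle relation compares solvable models with each other, and shows that the critical FK models on bi-periodic isoradial graphs share their large-scale geometry~\cite{DKKMO20,HM26}. Constructive renormalization treats weak non-integrable perturbations of free fermions, such as the Ising and dimer models~\cite{Spe00,GGM12,GMT17}. Neither applies to a generic perturbation of the three-state Potts model. In this paper we show that conformal invariance of the unperturbed model is by itself enough to control such perturbations.

Fix $q\in(1,4)$, so that $\kappa\in(4,6)$, and let $\Lambda_n=[-n,n]^2$. We call an object \emph{symmetric} if it is invariant under the rotation by $\pi/2$ about the origin. An \emph{edge} joins two nearest neighbors of $\Z^2$, and a \emph{long bond} joins any other two vertices. A \emph{perturbation of range $\ell$ and size $\eps$} consists of
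\begin{itemize}
\item a symmetric function $V$ of the edges in $\Lambda_\ell$, with $|V|\le\eps$;
\item symmetric $\ell\Z^2$-periodic weights $w_b\in[0,\eps]$ on the long bonds $b$ of length at most $\ell$.
\end{itemize}
With $\tau_x$ denoting translation by $x$, the perturbed measure on configurations of edges and long bonds is
\begin{equation}\label{eq:model}
\mu^\xi_{\Lambda_n,p}[\omega]\ \propto\ \Big(\frac p{1-p}\Big)^{\#\{\text{open edges}\}}\,q^{k(\omega^\xi)}\prod_{b\text{ open}}w_b\ \exp\Big(\sum_{x\in\ell\Z^2}\tau_xV(\omega)\Big).
\end{equation}
The boundary condition $\xi$ specifies the configuration outside $\Lambda_n$ and an arbitrary wiring of the boundary vertices, and $k(\omega^\xi)$ is the number of clusters after this wiring. The sum is over the terms that meet $\Lambda_n$. The \emph{pure} model is the one with $V=0$, $w=0$ and $p=p_c$. We denote it by $\phi^\xi_{\Lambda_n}$, and by $\phi$ in infinite volume.

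Our main result is the following.

\begin{theorem}\label{thm:main}
Let $q\in(1,4)$, and assume conformal invariance of the pure model (Conjecture~\ref{conj}). For every $\ell$ and every open interval $I\ni p_c$ there are $\eps,c,C>0$ with the following property. Take any perturbation of range $\ell$ and size $\eps$, which may depend continuously on $p\in I$. Then there is $p_*\in I$ such that, for all $n$ and $\xi$, a sample $\omega$ of $\mu^\xi_{\Lambda_n,p_*}$ can be coupled with a configuration $\omega'$ so that:
\begin{itemize}
\item given the rest of $\omega'$, its law in $\Lambda_{n/2}$ is the pure measure with the induced boundary condition;
\item with probability at least $1-Cn^{-c}$, every cluster of either configuration with diameter at least $n^{1-c}$ is within Hausdorff distance $n^{1-c}$ of a cluster of the other.
\end{itemize}
If $w=0$, the second statement also holds for interfaces, in the uniform distance up to reparametrization.
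\end{theorem}

\begin{corollary}\label{cor:cle}
In the setting of Theorem~\ref{thm:main}, let $w=0$. Under any infinite-volume limit of the measures $\mu^\xi_{\Lambda_n,p_*}$, the rescaled loops converge locally to the whole-plane nested $\CLE_\kappa$.
\end{corollary}

\begin{corollary}\label{cor:potts}
Assume Conjecture~\ref{conj} for $q=3$. Consider the three-state Potts model on $\Z^2$ with symmetric translation-invariant couplings that equal $1$ on edges, lie in $[0,\eps]$ on long bonds of length at most $\ell$, and vanish otherwise. If $\eps=\eps(\ell)$ is small, then the phase transition is continuous, and the FK clusters at the critical temperature satisfy the conclusion of Theorem~\ref{thm:main}.
\end{corollary}

\begin{remark}[The hypothesis]
Nothing is assumed about the perturbed model. Conjecture~\ref{conj} concerns the pure model in simply connected domains with at most two wired arcs, under Carath\'eodory convergence of the domains. For $q=2$ it follows from~\cite{Smi10,CDHKS14,KS19,KS16,FPW24}. The results announced in~\cite{OAI26} concern Dobrushin interfaces in uniformly approximated Jordan domains, and whole-plane loops. We do not derive Conjecture~\ref{conj} from those statements. For $q\ne2$ our theorems are therefore conditional, as is the main theorem of~\cite{LWZ25}.
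\end{remark}

\subsection{Mixing beyond the leading order}

The mixing rate is $\Delta(R)=\phi^1_{\Lambda_R}[\omega_e]-\phi^0_{\Lambda_R}[\omega_e]$, where $e$ is an edge at the origin and $1,0$ stand for wired and free boundary conditions. It equals $R^{-\iota+o(1)}$, with $\iota<2$. A perturbation acts at about $R^2$ places in $\Lambda_R$, so at first order its effect grows with $R$. Universality requires that a shift of $p$ cancels this effect, and that the remainder decays faster than $R^{-2}$. The next theorem says that this is so. Let $\mathcal E$ be the average of $\omega_e$ over the four edges at the origin.

\begin{theorem}\label{thm:second}
Let $q\in(1,4)$ and assume Conjecture~\ref{conj}. There is $\beta_2>2$ such that, for every symmetric function $f$ of finitely many edges, there is a number $\ch(f)$ with
\[
\phi^\xi_{\Lambda_R}[f]-\phi[f]=\ch(f)\big(\phi^\xi_{\Lambda_R}[\mathcal E]-\phi[\mathcal E]\big)+O(R^{-\beta_2}),
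\]
uniformly in $\xi$. If $f$ is not symmetric, this holds with error $O(R^{-\beta_1})$ for every $\beta_1<\min(\iota+1,2)$.
\end{theorem}

We will prove a version that is uniform in $f$ and in the size of its support; see Theorem~\ref{thm:op}. The result agrees with the operator content predicted in physics, where the second thermal exponent is $\kappa-2>2$~\cite{Nie82}. Two candidates for slower decay must be excluded. One is the four-arm exponent $\alpha_4=1+\frac6\kappa-\frac\kappa8<2$. The other is a possible correction with exponent exactly $1$ or $2$ that comes from the distortion of conformal maps.

\subsection{Proof overview}

In Section~\ref{sec:prelim} we collect the inputs and introduce local operators.

In Section~\ref{sec:rg} we prove Theorem~\ref{thm:main} from Theorem~\ref{thm:op}. At each scale we consider hybrid models in which the perturbation is switched on in a union of blocks, and we show that the cost of switching one block decreases geometrically with the scale. The seam between perturbed and pure regions is itself a relevant defect when $\iota<1$. We cancel it by adding small multiples of crossing events on its pure side. One expanding coordinate remains, and we remove it by choosing $p$ with the nested interval argument of Bleher and Sinai~\cite{BS73}. The idea that universality should follow from an interpolation and a second-order estimate was proposed for Bernoulli percolation by Beffara~\cite{Bef08}.

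Theorem~\ref{thm:op} is proved by a blow-up argument, in the spirit of Simon's proof of the Schauder estimates~\cite{Sim97}. In Section~\ref{sec:fields} we show that limits of local operators are functions of a marked domain with a mean value property, and that conformal maps act on these functions unipotently. This reduces their classification to differential equations in finitely many variables, which we solve in Section~\ref{sec:class}. The equation for two marked points is related to the diffusion in~\cite{SSW09}. The one for four marked points uses the link between SLE and Dyson's Brownian motion~\cite{Car03}; compare~\cite{Zha20}.

\subsection{Outlook}

\begin{itemize}
\item Without symmetry, the stress tensor contributes at order $R^{-2}$, and the limit should be a linear image of $\CLE_\kappa$. We do not treat this case, nor perturbations that are not small.
\item Both endpoints of the range of $q$ are special. At $q=4$ the exponent $\kappa-2$ equals $2$. At $q=1$ boundary conditions no longer detect crossings; see~\eqref{eq:wirings}.
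\item Theorem~\ref{thm:main} concerns macroscopic geometry. It would be interesting to follow microscopic observables through the renormalization, so as to obtain the correlation functions and near-critical exponents of the perturbed model.
\end{itemize}

\noindent{\bf Notations.} Constants $c,C$ and those in $O(\cdot)$ and $\asymp$ depend only on $q$ and on the exponents fixed in~\eqref{eq:betas}, unless otherwise indicated. We write $\Lambda_r(x)=x+\Lambda_r$, and $B_r$ for the open disk of radius $r$ about $0$. Lattice distances are taken in the maximum norm. Conjecture~\ref{conj} is assumed throughout.

\section{FK percolation and local operators}\label{sec:prelim}

We list the known estimates in Section~\ref{ss:basic} and state the hypothesis in Section~\ref{ss:conj}. In Section~\ref{ss:op} we give the uniform version of Theorem~\ref{thm:second}.

\subsection{Basic properties}\label{ss:basic}

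We freely use the domain Markov property, self-duality, the FKG inequality and the increasing couplings of the pure model~\cite{Gri06}. Let $\Delta(r,R)$ be the difference between the probabilities of a horizontal open crossing of $\Lambda_r$ under $\phi^1_{\Lambda_R}$ and $\phi^0_{\Lambda_R}$. We need the following results.

\begin{itemize}
\item[(P1)] \emph{Crossing estimates}~\cite{DCST17,DCMT21}. In any discrete quad with any boundary condition, the probabilities of open and of dual crossings are bounded below in terms of the extremal distance alone. Consequently, the densities between two pure measures on a region are bounded if the region is surrounded, within both domains, by an annulus of fixed modulus.
\item[(P2)] \emph{Six arms}~\cite[Section 6]{DCMT21}. There is $\alpha_6>2$ such that, for any boundary condition, six interface segments cross $\Lambda_R\setminus\Lambda_r$ with probability at most $C(r/R)^{\alpha_6}$.
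\item[(P3)] \emph{Mixing rate}~\cite[Theorems 1.6 and 4.1]{DCM22}. For $R>4r$ we have $\Delta(r,R)\asymp\Delta(R)/\Delta(r)$, and the restrictions to $\Lambda_r$ of any two measures $\phi^\xi_{\Lambda_R}$ are within total variation distance $C\Delta(r,R)$.
\item[(P4)] \emph{Its exponent}~\cite[Section 1.3]{LWZ25}. Under the case $k=0$ of Conjecture~\ref{conj}, $\Delta(r,R)=(r/R)^{\iota+o(1)}$ as $R/r\to\infty$.
\end{itemize}
Since $\iota\in(\frac12,\frac54)$ and $\kappa>4$, we can fix exponents with
\begin{equation}\label{eq:betas}
\max(1,\iota)<\beta_1<\min(2,\iota+1),\qquad 2<\beta_2<\min\big(\alpha_6,\ \kappa-2,\ \beta_1+1,\ \tfrac94\big).
\end{equation}

\subsection{Marked domains and conformal invariance}\label{ss:conj}

A \emph{marked domain} $\Omega$ is a bounded simply connected domain containing $0$, with $2k$ marked prime ends, $k\in\{0,1,2\}$. Let $\psi:\D\to\Omega$ be the conformal map with $\psi(0)=0$ and $\psi'(0)=\CR(\Omega)>0$. We write the marked points as $\psi(e^{\ii\theta_i})$ with $\theta_1<\dots<\theta_{2k}<\theta_1+2\pi$. The arcs $(\theta_1,\theta_2)$ and $(\theta_3,\theta_4)$ are wired and the others are free. The data also include a \emph{type}. For $k=0$ the boundary is free or wired. For $k=2$ the two wired arcs are \emph{separate} or \emph{joined}. We set $r(\Omega)=\operatorname{dist}(0,\partial\Omega)$.

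We write $\Omega_j\to\Omega$ if the domains are uniformly bounded, $\psi_j\to\psi$ locally uniformly, and the angles and types converge. Arcs whose angular length tends to zero are erased from the limit, and in that case we call the convergence \emph{degenerate}. For fixed $0<r<R$, the marked domains with $B_r\subset\Omega\subset B_R$ form a sequentially compact set.

\begin{conjecture}\label{conj}
Let $\Omega_j$ be discrete marked domains with mesh tending to zero, and let $\Omega_j\to\Omega$ without degeneration. Sample the pure model in $\Omega_j$, orient its interfaces (loops and $k$ chords) with open edges on their left, and map them to $\D$ by $\psi_j^{-1}$.
\begin{itemize}
\item[(a)] This collection converges in law, in the topology where curves of diameter larger than $\eps$ are matched within uniform distance $\eps$. The limit depends only on the angles and the type, equivariantly under rotations. For $k=0$ it is the nested $\CLE_\kappa$.
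\item[(b)] For $k=1,2$, the chord from $\theta_i$ converges to $\SLE_\kappa$ with partition function $\mathcal Z$. That is, as long as the marked points stay apart, its radial Loewner data converge to the solution of
\[
d\theta_i=\sqrt\kappa\,dB_t+\kappa\,\partial_i\log\mathcal Z\,dt,\qquad d\theta_l=\cot\tfrac{\theta_l-\theta_i}2\,dt\quad(l\ne i).
\]
For $k=1$, $\mathcal Z=\sin^{1-6/\kappa}\frac{\theta_2-\theta_1}2$. For $k=2$, $\mathcal Z$ is a positive linear combination, depending on the type, of the two pure partition functions of $\SLE_\kappa$ in $\D$.
\end{itemize}
\end{conjecture}

For $k=1$, part (b) describes chordal $\SLE_\kappa$ in radial coordinates~\cite{SW05}. For $k=2$ see~\cite{Dub07,MW18,FPW24}. In that case we only use the following two facts, where $S=\prod_{i<l}\sin\frac{\theta_l-\theta_i}2$:
\begin{gather}
0<\mathcal Z\le CS^{1-6/\kappa},\qquad \mathcal D_i\mathcal Z=\frac{(6-\kappa)(\kappa-2)}{8\kappa}\,\mathcal Z,\label{eq:Z}\\
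\mathcal D_i:=\frac\kappa2\partial_i^2+\sum_{l\ne i}\Big(\cot\tfrac{\theta_l-\theta_i}2\,\partial_l-\frac{6-\kappa}{4\kappa}\sin^{-2}\tfrac{\theta_l-\theta_i}2\Big).\notag
\end{gather}
The equation is the null-vector equation in disk coordinates. The bound holds because $\kappa<6$ and a pure partition function is a bounded function of the cross-ratio times the product of $\sin^{1-6/\kappa}\frac{\theta_l-\theta_i}2$ over its two links.

\subsection{Local operators}\label{ss:op}

A \emph{local operator} in a box $\Lambda$ is a real function $\sigma$ on the partitions $\pi$ of $\partial\Lambda$, planar or not. For a graph $G\supset\Lambda$ with boundary condition $\xi$, let
\[
Z^\xi_G(\sigma)=\sum_\pi\sigma(\pi)\,Z^{\xi,\pi}_{G\setminus\Lambda}.
\]
Here $Z^{\xi,\pi}_{G\setminus\Lambda}$ is the sum of $\sqrt q^{\,\#\text{open edges}}q^{\#\text{clusters}}$ over configurations outside $\Lambda$, with the wirings $\xi$ and $\pi$.

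A function $f$ of the edges in $\Lambda$ defines an operator. Its value at $\pi$ is the sum of $f(\omega)\sqrt q^{\,\#\text{open edges}}q^{\#\text{interior clusters}}$ over the configurations $\omega$ in $\Lambda$ that induce $\pi$. We put $\av\sigma^\xi_G=Z_G^\xi(\sigma)/Z_G^\xi(1)$, so that $\av f^\xi_G=\phi^\xi_G[f]$. The domain Markov property holds for operators: if edges outside $\Lambda$ are revealed under the pure measure, then $\av\sigma^\xi_G$ is the expectation of the value of $\sigma$ in the unrevealed graph.

By summing over the pure edges in between, we regard an operator in $\Lambda$ as an operator in any larger box. Define
\[
\|\sigma\|_\Lambda=\max_\xi\,\av{|\sigma|}^\xi_\Lambda,\qquad \|\sigma\|_R=\|\sigma\|_{\Lambda_R},
\]
where the absolute value is taken after $\sigma$ is regarded as an operator in $\Lambda$. This norm does not increase with $\Lambda$, and it bounds $|\av\sigma^\xi_G|$ whenever $G\supset\Lambda$. For functions, $\|f\|_\Lambda\le\max_\xi\phi^\xi_\Lambda[|f|]$.

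\begin{lemma}\label{lem:ratio}
Let $\nu_0$ be a pure measure on a graph that contains $\Lambda$ and an annulus around $\Lambda$. Let $E$ and $E^*$ be the events that the annulus contains an open, respectively dual, circuit around $\Lambda$. Let $H$ be the event that a given set of edges beyond the annulus is entirely open, or the event that it is entirely closed, and put $\nu_1=\nu_0[\,\cdot\mid H]$. Then every operator $\sigma$ in $\Lambda$ satisfies
\[
|\av\sigma_{\nu_1}-\av\sigma_{\nu_0}|\le\max\Big(\Big|\frac{\nu_1[E]}{\nu_0[E]}-1\Big|,\Big|\frac{\nu_1[E^*]}{\nu_0[E^*]}-1\Big|\Big)\,\|\sigma\|_\Lambda .
\]
\end{lemma}

\begin{proof}
Let $\nu_0^\pi$ be the pure measure outside $\Lambda$ with inner wiring $\pi$. If $\sigma$ is the indicator of $\pi$, then $\av\sigma_{\nu_1}/\av\sigma_{\nu_0}=\nu_0^\pi[H]/\nu_0[H]$. Condition $\nu_0$ on the innermost open circuit in the annulus. Outside this circuit the measure dominates $\nu_0^\pi$. With a dual circuit it is dominated by $\nu_0^\pi$. Hence $\nu^\pi_0[H]$ lies between $\nu_0[H\mid E]$ and $\nu_0[H\mid E^*]$. By Bayes' formula, the ratio lies between $\nu_1[E]/\nu_0[E]$ and $\nu_1[E^*]/\nu_0[E^*]$. Now sum over $\pi$.
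\end{proof}

Put $\Delta_R(\sigma)=\av\sigma^1_{\Lambda_R}-\av\sigma^0_{\Lambda_R}$. Lemma~\ref{lem:ratio}, (P1) and (P3) show that $\av\sigma=\lim_R\av\sigma^0_{\Lambda_R}$ exists, and that for $\sigma$ in $\Lambda_r$ and $R\ge10r$,
\begin{equation}\label{eq:first}
|\Delta_R(\sigma)|+|\av\sigma^0_{\Lambda_R}-\av\sigma|\le C\Delta(r,R)\|\sigma\|_r .
\end{equation}
We call $\sigma$ \emph{centered} if $\av\sigma=0$. Let $X_r$ be the sum of the indicators of the horizontal and vertical open crossings of $\Lambda_r$, minus its mean under $\phi$. It is symmetric, and $\Delta_R(X_r)=2\Delta(r,R)$.

\begin{theorem}\label{thm:op}
There is a linear functional $\ch$ on local operators, invariant under lattice translations and the rotation by $\pi/2$, with $\ch(1)=0$, $\ch(\omega_e)=1$ and $\ch(X_r)\asymp1/\Delta(r)$, such that the following holds. For every centered operator $\sigma$ in $\Lambda_r$ and every $R\ge r$,
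\begin{equation}\label{eq:op}
|\ch(\sigma)|\le C\|\sigma\|_r/\Delta(r),\qquad
\|\sigma\|_R\le C(r/R)^\beta\|\sigma\|_r+C|\ch(\sigma)|\Delta(R).
\end{equation}
Here $\beta=\beta_1$ in general, and $\beta=\beta_2$ if $\sigma$ is symmetric.
\end{theorem}

We call $\ch(\sigma)$ the \emph{charge} of $\sigma$. Theorem~\ref{thm:second} is the case $\sigma=f-\phi[f]-\ch(f)(\mathcal E-\phi[\mathcal E])$.

\section{Derivation of universality}\label{sec:rg}

In this section we prove Theorem~\ref{thm:main} and its corollaries, assuming Theorem~\ref{thm:op}. Section~\ref{ss:dist} introduces a distance between interactions, Section~\ref{ss:step} contains the renormalization step, and Section~\ref{ss:mainproof} iterates it.

\subsection{Comparing interactions}\label{ss:dist}

An \emph{interaction} $u$ consists of nonnegative weights on long bonds and of a locally finite family of functions, called \emph{terms}, each depending on finitely many edges. It defines weights as in~\eqref{eq:model}, with $p=p_c$ and the sum of the terms in the exponent. A different value of $p$ is encoded by the terms $t\omega_e$, where $e^t\sqrt q=p/(1-p)$. The pure model is $u=0$.

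Let $\Lambda$ be a finite set of vertices. Its boundary vertices are those incident to an edge, or a long bond of positive weight, that is not contained in $\Lambda$. For a boundary condition $\xi$, let $Z^\xi_\Lambda[u]$ be the vector indexed by the partitions $\pi$ of the boundary vertices, whose entry at $\pi$ is the total weight of the configurations in $\Lambda$ inducing $\pi$. If $u$ and $u'$ differ only by terms and bonds contained in $\Lambda$, set
\[
d_\Lambda(u,u')=\inf_{z>0}\ \max_\xi\ \frac{|zZ^\xi_\Lambda[u']-Z^\xi_\Lambda[u]|}{|Z^\xi_\Lambda[u]|},
\]
where $|\cdot|$ is the $\ell^1$ norm. Note that $z$ may not depend on $\xi$. The following properties are immediate from the definition.
\begin{itemize}
\item[(D1)] $d_\Lambda$ does not increase with $\Lambda$, and $1+d_\Lambda(u,u'')\le(1+d_\Lambda(u,u'))(1+d_\Lambda(u',u''))$.
\item[(D2)] Adding terms of total supremum norm $\eta\le1$ to $u$ and $u'$ changes $d_\Lambda(u,u')$ by $O(\eta)$.
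\end{itemize}
A finite interaction $u$ contained in a box $\Lambda$ defines a local operator. Let $W(u)$ be this operator normalized by $\av{W(u)}=1$. Since $\av\cdot$ is an average of the functionals $\av\cdot^\xi_\Lambda$, we also have:
\begin{itemize}
\item[(D3)] If $d_\Lambda(0,u)$ is small, then $\|W(u)-1\|_\Lambda\le Cd_\Lambda(0,u)$ and $d_\Lambda(u,u')\le2\|W(u')-W(u)\|_\Lambda$.
\end{itemize}

Changes made in separate regions interact only at second order.

\begin{lemma}\label{lem:product}
Let $u^{10},u^{01},u^{11}$ be obtained from $u^{00}$ by making a change inside $\Lambda^{(1)}$, a change inside $\Lambda^{(2)}$, or both. Suppose that $\Lambda^{(1)},\Lambda^{(2)}\subset\Lambda$ and that no term or bond meets both sets. Suppose that $d_{\Lambda^{(1)}}(u^{00},u^{10})$ and $d_{\Lambda^{(2)}}(u^{00},u^{01})$ are less than a small number $\delta$. Then
\begin{equation}\label{eq:prod1}
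d_\Lambda(u^{00},u^{10})\le d_\Lambda(u^{01},u^{11})+O(\delta^2).
\end{equation}
If moreover the interactions are contained in the box $\Lambda$ and $d_\Lambda(0,u^{00})\le\delta$, then
\begin{equation}\label{eq:prod2}
\|W(u^{11})-W(u^{10})-W(u^{01})+W(u^{00})\|_\Lambda=O(\delta^2).
\end{equation}
\end{lemma}

\begin{proof}
Let $z_1,z_2$ be constants that realize the two bounds, and put $Y^{ab}=z_1^az_2^bZ^\xi_\Lambda[u^{ab}]$. Fix the configuration outside $\Lambda^{(1)}\cup\Lambda^{(2)}$. The weight of a pair of partitions $(\pi_1,\pi_2)$ is then the product of a factor for each set and a power of $q$. In the mixed difference, each factor is replaced by a difference. For fixed $\pi_2$, everything outside $\Lambda^{(1)}$ acts as a boundary condition. We sum absolute values over $\pi_1$, then over $\pi_2$, then over the rest, and get
\[
|Y^{11}-Y^{10}-Y^{01}+Y^{00}|\le\delta^2|Y^{00}|,\qquad |Y^{ab}-Y^{00}|\le3\delta|Y^{00}| .
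\]
A constant $z$ that nearly minimizes $\max_\xi|zY^{11}-Y^{01}|/|Y^{01}|$ equals $1+O(\delta)$. The vectors $zY^{11}-Y^{01}$ and $zY^{10}-Y^{00}$ differ by the mixed difference plus $(z-1)(Y^{11}-Y^{10})$. This gives~\eqref{eq:prod1}.

For~\eqref{eq:prod2}, divide the operators corresponding to the $Y^{ab}$ by the mean of the one with $a=b=0$. We obtain operators $\widetilde W^{ab}=1+O(\delta)$ with mixed difference $O(\delta^2)$. Then $W(u^{ab})=\widetilde W^{ab}-\av{\widetilde W^{ab}}+1+O(\delta^2)$, and the claim follows.
\end{proof}

\subsection{One renormalization step}\label{ss:step}

\begin{definition}\label{def:system}
A \emph{hybrid system at scale $R$} for an interaction $u_*$ is a family of interactions $u[A]$, $A\subset R\Z^2$, such that:
\begin{itemize}
\item $u[\emptyset]=0$ and $u[R\Z^2]=u_*$;
\item $A\mapsto u[A]$ commutes with translations by $R\Z^2$ and with the rotation by $\pi/2$;
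\item all terms and bonds have diameter at most $R$, and a term or bond weight with support $Y$ depends on $A$ only through the points $x\in A$ with $Y\subset\Lambda_R(x)$.
\end{itemize}
Its \emph{size} $\delta$ is the supremum of $d_{\Lambda_{2R}(x)}(u[A],u[A'])$ over $x\in R\Z^2$ and over sets $A,A'$ that differ only at $x$.
\end{definition}

For finite nonempty $B\subset R\Z^2$, and for $x\in A$, define the centered operators
\[
L(B)=\sum_{B'\subset B}(-1)^{|B\setminus B'|}W(u[B']),\qquad
L_x(A)=\sum_{\substack{B:\ x\in B\subset A\\ \operatorname{diam}B\le5R}}\frac{L(B)}{|B|}.
\]
For small $\delta$, (D1) and (D3) give $\|L_x(A)\|_{\Lambda_{7R}(x)}\le C\delta$. We call $x\in A$ a \emph{bulk point} if $A$ contains $R\Z^2\cap\Lambda_{5R}(x)$, and a \emph{seam point} otherwise. At a bulk point, $L_x(A)=\tau_xL_*$ for a fixed symmetric operator $L_*$. The \emph{mass} of the system is
\[
m=\ch(L_*)\Delta(R).
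\]

\begin{proposition}\label{prop:step}
There are an odd integer $K$ and constants $C_1,C_2,\delta_*>0$ with the following property. Let a hybrid system at scale $R$ have size $\delta\le\delta_*$ and mass $m$. Then there is a hybrid system for the same $u_*$ at scale $R'=KR$, depending continuously on the given one, whose size and mass satisfy
\begin{equation}\label{eq:step}
\delta'\le\frac\delta8+C_1|m'|,\qquad |m'-\lambda_Rm|\le C_2\delta^2,\qquad \lambda_R:=K^2\frac{\Delta(R')}{\Delta(R)}\ge4 .
\end{equation}
\end{proposition}

\begin{proof}
We take $K$ large, and then $\delta_*$ small depending on $K$. By (P3) and (P4), $\lambda_R\ge4$ for all $R$ once $K$ is large.

\emph{Step 1: construction.} For $\mathsf A\subset R'\Z^2$, let $A$ be the set of points of $R\Z^2$ whose nearest point in $R'\Z^2$ belongs to $\mathsf A$. For a seam point $x$ of $A$, let $P_x$ be the set of $y\in R\Z^2\cap\Lambda_{20R}(x)$ at distance at least $4R$ from $A$. It is nonempty because the complement of $A$ is a union of $K\times K$ blocks. Define the counterterm
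\[
v_x=-\frac{\ch(L_x(A))}{|P_x|\,\ch(X_R)}\sum_{y\in P_x}\tau_yX_R ,
\]
and put $v_x=0$ at bulk points. Let $u'[\mathsf A]$ be $u[A]$ together with the summands of all the $v_x$ as new terms. For large $K$ this is a hybrid system at scale $R'$ for $u_*$.

By Theorem~\ref{thm:op}, $|v_x|\le C\delta$. At a seam point, $\widetilde L_x(A):=L_x(A)+v_x$ is centered, has charge zero, and has norm at most $C\delta$ in $\Lambda_{21R}(x)$. At a bulk point, $\widetilde L_x(A)=\tau_xL_*$. Hence~\eqref{eq:op} gives
\begin{equation}\label{eq:decay}
\|\widetilde L_x(A)\|_{\Lambda_{R'/2}(x)}\le
\begin{cases}
CK^{-\beta_1}\delta&\text{at seam points},\\
CK^{-\beta_2}\delta+CK^{-2}\lambda_R|m|&\text{at bulk points}.
\end{cases}
\end{equation}

\emph{Step 2: linearization.} Let $A_0\subset A\cap\Lambda_{6R'}$, and let $u_0$ be $u[A_0]$ together with the counterterms $v_x$, $x\in A_0$. We claim that
\begin{equation}\label{eq:linear}
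W(u_0)=1+\sum_{x\in A_0}\big(L_x(A_0)+v_x\big)+O_K(\delta^2)
\end{equation}
in the norm of any box containing the $22R$-neighborhood of $A_0$.

By M\"obius inversion, $W(u[A_0])-1$ is the sum of $L(B)$ over the nonempty $B\subset A_0$. If $B$ has two points at distance more than $5R$, then $L(B)$ is a signed sum of mixed differences with respect to these two points. It is then $O_K(\delta^2)$ by (D1) and~\eqref{eq:prod2}. The other sets $B$ give $\sum_xL_x(A_0)$. The counterterms are supported away from $\bigcup_{x\in A_0}\Lambda_{2R}(x)$. So~\eqref{eq:prod2} separates them from $u[A_0]$, and expanding their exponential proves~\eqref{eq:linear}.

\emph{Step 3: the mass.} For $x\in R\Z^2$, let $\mathsf S_x\subset R'\Z^2$ be the set of centers of the $K\times K$ blocks that meet $R\Z^2\cap\Lambda_{5R}(x)$. Then $x$ is a bulk point of $A$ if and only if $\mathsf S_x\subset\mathsf A$. Seam points carry no charge, so for $\mathsf A\subset\Lambda_{5R'}$, formulas~\eqref{eq:linear} and~\eqref{eq:op} give
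\[
\ch\big(W(u'[\mathsf A])\big)=\ch(L_*)\sum_x\mathbf 1_{\mathsf S_x\subset\mathsf A}+O_K\big(\delta^2/\Delta(R)\big).
\]
The M\"obius transform of $\mathsf A\mapsto\mathbf 1_{\mathsf S_x\subset\mathsf A}$ is $\mathsf B\mapsto\mathbf 1_{\mathsf B=\mathsf S_x}$. The bulk operator $L'_*$ of the new system therefore satisfies
\[
\ch(L'_*)=\ch(L_*)\sum_x\frac{\mathbf 1_{0\in\mathsf S_x}}{|\mathsf S_x|}+O_K\big(\delta^2/\Delta(R)\big).
\]
By periodicity the sum equals $K^2$. Thus $m'=\lambda_Rm+O_K(\delta^2)$.

\emph{Step 4: the size.} Let $\mathsf A^0,\mathsf A^1$ differ only at the origin. Let $A^0,A^1$ be the corresponding subsets of $R\Z^2$, and put $u^{a0}=u'[\mathsf A^a]$. Obtain $u^{a1}$ from $u^{a0}$ by deleting from $A^a$ the points in $\Lambda_{1.8R'}\setminus\Lambda_{0.8R'}$, together with their counterterms. By (D1) and (D2), Lemma~\ref{lem:product} applies to $\Lambda^{(1)}=\Lambda_{0.7R'}$ and $\Lambda^{(2)}=\Lambda_{1.9R'}\setminus\Lambda_{0.75R'}$, with $O_K(\delta)$ in place of $\delta$. So
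\[
d_{\Lambda_{2R'}}(u^{00},u^{10})\le d_{\Lambda_{1.5R'}}(u^{01},u^{11})+O_K(\delta^2).
\]
In $\Lambda_{1.5R'}$, the interactions $u^{a1}$ are of the form treated in Step 2, with $A_0=A^a\cap\Lambda_{0.8R'}$. We apply (D3) and subtract the two expansions~\eqref{eq:linear}. The summands with $x\notin\Lambda_{0.6R'}$ cancel. The others equal $\widetilde L_x(A^a)$, and they come from at most $CK$ seam points and $CK^2$ bulk points. By~\eqref{eq:decay},
\[
\delta'\le C\big(K^{1-\beta_1}+K^{2-\beta_2}\big)\delta+C\lambda_R|m|+O_K(\delta^2).
\]
Since $\beta_1>1$ and $\beta_2>2$, this and Step 3 give~\eqref{eq:step}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{ss:mainproof}

\begin{proof}[Proof of Theorem~\ref{thm:main} assuming Theorem~\ref{thm:op}]
In this proof constants may depend on $\ell$. Parametrize $p$ by $t\in[-t_0,t_0]$ as in Section~\ref{ss:dist}, with $t_0$ small, and let $\eps=t_0^2$. Let $u_*$ be the resulting interaction and $R_0=10\ell$. Define $u[A]$ by multiplying each term and long bond weight of $u_*$ by the fraction of the points of $R_0\Z^2$ nearest to its center that belong to $A$. This is a hybrid system at scale $R_0$. Expanding to first order in a fixed finite box, and using $\ch(\omega_e)=1$, we find
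\[
\delta_0\le Ct_0,\qquad m_0=c_0t+O(t_0^2),\qquad c_0=2R_0^2\Delta(R_0)>0 .
\]

Put $R_k=K^kR_0$ and $\eps_k=2^{-k-1}c_0t_0$. Choose $C_3\ge2C_1$, independent of $t_0$, with $\delta_0\le C_3\eps_0$. We construct nested closed intervals $I_k$ of values of $t$. On $I_k$ the $k$-th iterate of Proposition~\ref{prop:step} is defined, $|m_k|\le\eps_k$ and $\delta_k\le C_3\eps_k$. Moreover $m_k$ takes the values $-\eps_k$ and $\eps_k$ at the two endpoints.

The interval $I_0$ exists by the intermediate value theorem. Given $I_k$, the function $m_{k+1}$ is continuous on it. At the endpoints it has opposite signs and absolute value at least $4\eps_k-C_2C_3^2\eps_k^2>\eps_{k+1}$, if $t_0$ is small. So there is a subinterval $I_{k+1}$ on which $m_{k+1}$ has the required properties. On it,
\[
\delta_{k+1}\le C_3\eps_k/8+C_1\eps_{k+1}\le C_3\eps_{k+1}.
\]
Let $p_*$ correspond to a point of $\bigcap_kI_k$. Then $\delta_k\le CR_k^{-\eta}$ for all $k$, with $\eta=\log2/\log K$.

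Now let $n$ be large, and let $R=R_k$ be the largest scale with $R\le n^{1-\eta/4}$. We pass from $u_*=u[R\Z^2]$ to $u[R\Z^2\setminus\Lambda_{3n/4}]$, which is pure in $\Lambda_{n/2}$. We delete the points in $25$ rounds, one for each residue class modulo $5R\Z^2$. Within a round, the boxes $\Lambda_{2R}(x)$ are disjoint. Consider the data formed by the configuration outside these boxes and the partitions induced by their interiors. Deleting one point changes the law of these data by $O(\delta_k)$ in total variation, for every $\xi$. Hence the measures before and after the round can be coupled so that the data agree, except with probability
\[
C(n/R)^2\delta_k\le Cn^{-\eta/4}.
\]
When the data agree, the clusters not contained in a single box correspond to each other, within Hausdorff distance $CR$. If $w=0$, the partition determines how interfaces are paired inside each box, so the interfaces also correspond within uniform distance $CR$. Composing the $25$ couplings proves the theorem with $c=\eta/5$.
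\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:cle} and~\ref{cor:potts}]
Apply Theorem~\ref{thm:main} with $n=LR$, rescale by $R$, and let $R\to\infty$ and then $L\to\infty$. By (P3), the loops have the same local limit as those of $\phi^0_{\Lambda_{LR}}$. By Conjecture~\ref{conj}, this is the local limit of $\CLE_\kappa$ in large domains, which is the whole-plane $\CLE_\kappa$.

The Potts model with couplings $J$ at temperature $T$ corresponds to $p=1-e^{-1/T}$, $V=0$ and $w_b=e^{J_b/T}-1$. Let $T_*$ correspond to $p_*$. By Theorem~\ref{thm:main} and (P1), at $T_*$ the wired probability that $0$ is connected to $\partial\Lambda_n$ tends to zero. So the spontaneous magnetization vanishes and $T_*\ge T_c$. Clusters of diameter comparable to $n$ occur in $\Lambda_n$ with probability bounded below, so connection probabilities do not decay exponentially. By sharpness of the phase transition~\cite{DRT19}, $T_*=T_c$.
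\end{proof}

\section{Scaling limits of local operators}\label{sec:fields}

The rest of the paper concerns only the pure model. We fix a sequence of meshes tending to zero, indexed by $j$, and measure lengths in macroscopic units. In Section~\ref{ss:explore} we show that marked domains suffice to test local operators. In Section~\ref{ss:fields} we characterize the limits of operators, and in Section~\ref{ss:action} we study the action of conformal maps on them.

\subsection{Exploration and continuity}\label{ss:explore}

Let $g$ be conformal on a neighborhood of $\overline\D$ with $g(0)=0$, and put $U_n=g(2^{-n}\D)$. Consider the pure model on a graph containing $\overline{U_0}$. Reveal the edges outside $U_0$, and follow every interface that enters $U_0$ until it leaves $U_0$ or reaches $U_n$. Let $2k_n$ be the number that reach $U_n$. The unrevealed component of the origin lies between $U_n$ and $U_0$, and its boundary has $k_n$ wired and $k_n$ free arcs. If $k_n=0$ it is entirely wired or entirely free. These are the flower domains of~\cite{DCM22}.

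We run this exploration for $n=1,2,\dots$ and stop at the first index $N$ with $k_N\le2$. It then leaves a marked domain. By (P2),
\begin{equation}\label{eq:tail}
\Pp[N>n]\le C_g\,2^{-\alpha_6n},
\end{equation}
and $C_g$ does not depend on $g$ when $g$ is a dilation.

\begin{lemma}\label{lem:kernel}
Let $\Omega_j\to\Omega$ without degeneration, with $\overline{U_0}\subset\Omega$. The marked domain left by the exploration converges in law, jointly with $N$, to a random marked domain $\Omega^g$. If $\chi$ is a bounded conformal map on $\Omega$ fixing $0$, then $\chi(\Omega^g)$ has the law of $(\chi\Omega)^{\chi\circ g}$. For an annulus in $\Omega$ bounded by two analytic curves around $0$, the probabilities of an open and of a dual circuit converge to positive limits that do not depend on the sequence $\Omega_j$.
\end{lemma}

\begin{proof}
Realize the convergence in Conjecture~\ref{conj}(a) almost surely. We first claim that almost surely no limiting interface touches a given analytic Jordan curve without crossing it. In the free unit disk this holds for all but countably many circles about $0$, because $|z|$ has only countably many local extreme values along countably many curves. The property is local and conformally invariant, so it passes to the general case by the absolute continuity in (P1).

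It follows that the explored arcs of macroscopic diameter converge, together with their endpoints. So each $k_n$ is eventually constant, the explored set converges in the Hausdorff sense, and the unrevealed component converges in the Carath\'eodory sense. Its marked points converge as well, since they lie on $\partial U_n$ and are accessible from $U_n$. For $k_N=2$, the type is determined by how the four arcs are paired by the interfaces and the wiring outside. For $k_N=0$, it is determined by the orientation of the outermost loop in $U_0$ that surrounds $0$. The limit is thus a conformally covariant function of the limiting interfaces.

Finally, explore in the same way across the given annulus. An open circuit exists if and only if no interface crosses the annulus, and either the remaining domain is wired or some loop in the annulus surrounds $0$. So its probability converges, and the limit is positive by (P1). Dual circuits are treated alike.
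\end{proof}

\begin{lemma}\label{lem:stable}
Let $\Omega_j\to\Omega$ and $\Omega'_j\to\Omega$, possibly with degeneration, and let $\Lambda\subset\Omega$ be a closed box centered at $0$. Then $|\av\sigma_{\Omega_j}-\av\sigma_{\Omega'_j}|\le o(1)\|\sigma\|_\Lambda$, uniformly over operators $\sigma$ in $\Lambda$.
\end{lemma}

\begin{proof}
Fix an annulus in $\Omega$ around $\Lambda$. By Lemma~\ref{lem:ratio}, we may condition a set of edges near the boundary to be all open or all closed, provided that the two circuit probabilities change by $o(1)$.

We first remove degenerate arcs, one at a time. Suppose that the angular length of a wired arc tends to zero, and close all edges incident to it. In the increasing coupling, reveal the larger configuration outward from the arc until a dual crosscut surrounds it. By (P1), with probability $1-o(1)$ this happens within a small conformal distance of the arc. At most one wired arc remains beyond the crosscut, so the two configurations can be taken equal there. Hence the circuit probabilities change by $o(1)$. A short free arc is removed by the dual argument.

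Now suppose that neither sequence degenerates. Let $\Omega''_j$ be a discretization of $\psi((1-\eps_j)\D)$ with the angles and type of $\Omega$, where $\eps_j\to0$ slowly enough that $\Omega_j''\subset\Omega_j\cap\Omega_j'$. Cut $\Omega_j\setminus\Omega''_j$ into sectors by conformally short paths between corresponding marked points. Open the edges in the sectors along the wired arcs, and then close the edges in the other sectors. This turns $\Omega_j$ into $\Omega''_j$, through an intermediate marked domain that also converges to $\Omega$. By Lemma~\ref{lem:kernel}, the circuit probabilities change by $o(1)$ at both steps. The same applies to $\Omega'_j$.
\end{proof}

We also need an algebraic observation. In a discrete marked domain with $k=2$ and joined arcs, write $Z(\sigma)=z_0+z_1$, where $z_1$ is the contribution of the configurations in which the two arcs are connected inside the domain. Then
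\begin{equation}\label{eq:wirings}
Z^{\rm joined}(\sigma)=z_0+z_1,\qquad Z^{\rm separate}(\sigma)=qz_0+z_1 .
\end{equation}
Since $q\ne1$, this system is invertible. For either type, $(|z_0|+|z_1|)/Z(1)$ is therefore at most $C\max(|\av\sigma_{\rm joined}|,|\av\sigma_{\rm separate}|)$.

\subsection{Fields}\label{ss:fields}

\begin{definition}\label{def:field}
Let $U\ni0$ be a simply connected domain and $\beta<\alpha_6$. A \emph{field of order $\beta$} on $U$ is a real function $F$ on the marked domains contained in $U$, continuous along convergent sequences (degenerate or not), such that $|F(\Omega)|\le C_F\,r(\Omega)^{-\beta}$ for $r(\Omega)\le1$ and
\begin{equation}\label{eq:mean}
F(\Omega)=\E[F(\Omega^g)]\qquad\text{whenever }g(\overline\D)\subset\Omega .
\end{equation}
We write $M_F(\rho)=\sup_{\Omega\subset B_\rho}r(\Omega)^\beta|F(\Omega)|$.
\end{definition}

The expectation converges absolutely by~\eqref{eq:tail}. Taking $g(z)=\rho z$ with $\rho\to0$ shows that a field of negative order is zero, and that a field vanishing on all small domains is zero. We may therefore shrink $U$ freely. Constants are fields. By Lemma~\ref{lem:kernel}, if $F$ is a field and $\chi$ is a conformal map fixing $0$, then $F\circ\chi$ is a field of the same order.

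The next two lemmas show that fields are the limits of local operators.

\begin{lemma}\label{lem:limit}
Let $0\le\beta<\alpha_6$. Let $\sigma_j$ be operators in $\Lambda_{r_j}$, with $r_j\to0$ and $\|\sigma_j\|_t\le Ct^{-\beta}$ for $r_j\le t\le1$. Along a subsequence there is a field $F$ of order $\beta$ on $\C$ such that $\av{\sigma_j}_{\Omega_j}\to F(\Omega)$ whenever $\Omega_j\to\Omega$. If $F=0$, then $\|\sigma_j\|_1\to0$.
\end{lemma}

\begin{proof}
Lemma~\ref{lem:stable} and a diagonal argument give a continuous limit $F$ with the required growth. Apply the domain Markov property to the exploration stopped at $\min(N,n)$. The event $\{N>n\}$ contributes $O(2^{-(\alpha_6-\beta)n})$. Letting $j\to\infty$ and then $n\to\infty$ gives~\eqref{eq:mean}.

For the last claim, explore in $\Lambda_1$ with $g(z)=z/2$ and an arbitrary boundary condition. The partition induced on $\partial\Lambda_1$ is determined by the revealed edges and, when $k_N=2$, by whether the two wired arcs are connected inside the remaining domain. By~\eqref{eq:wirings},
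\[
\|\sigma_j\|_1\le C\max_{B_{2^{-n-1}}\subset\Omega\subset B_1}|\av{\sigma_j}_\Omega|+C2^{-(\alpha_6-\beta)n}.
\]
If $F=0$, the maximum tends to zero by compactness. Now let $n\to\infty$.
\end{proof}

\begin{lemma}\label{lem:represent}
Let $F$ be a field of order $\beta\ge0$ on $U\supset B_{2\rho}$. There are functions $f_j$ of the edges in $B_\rho$ such that $\|f_j\|_\rho\le C_\beta M_F(\rho)\rho^{-\beta}$, and $\phi_{\Omega_j}[f_j]\to F(\Omega)$ whenever $\Omega_j\to\Omega$ and $B_{2\rho}\subset\Omega\subset U$.
\end{lemma}

\begin{proof}
Explore with $g(z)=\rho z$, and let $n_j\to\infty$ slowly. On $\{N>n_j\}$ put $f_j=0$. Otherwise, if $k_N\le1$, let $f_j$ be the value of $F$ on the remaining domain. If $k_N=2$, the type of the remaining domain is not determined by the edges in $B_\rho$. In this case we let $f_j$ take two values, according to whether the wired arcs are connected inside. By~\eqref{eq:wirings}, we can choose them so that the conditional expectation of $f_j$ equals the value of $F$ for both types. The conditional expectation of $|f_j|$ is then at most $C_\beta M_F(\rho)(2^{-N}\rho)^{-\beta}$. So~\eqref{eq:tail} gives the norm bound and uniform integrability. Convergence follows from Lemma~\ref{lem:kernel} and~\eqref{eq:mean}, and it extends to degenerate sequences by Lemma~\ref{lem:stable}.
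\end{proof}

The lemma and the domain Markov property give an \emph{optional stopping} principle. Suppose that an exploration of $\Omega_j\to\Omega$ stays away from the origin and leaves a marked domain. Then $F(\Omega)=\E[F(\Omega')]$ for every subsequential limit in law $\Omega'$ of that domain. We use this first to create a short boundary arc.

\begin{lemma}\label{lem:seed}
Let $\Omega$ be a disk centered at $0$ with $k\le1$, and let $x$ be an interior point of its free arc. For small $\eps$ there is a random marked domain $\Omega'$ with $F(\Omega)=\E[F(\Omega')]$ for all fields $F$, of the following form. It is obtained by removing a subset of the $2\eps$-neighborhood of $x$, and creating there a wired arc of angular length $\vartheta\in[0,C\eps]$, separate from any other wired arc. Moreover $\Pp[\vartheta\ge c\eps]\ge c$. The constants may depend on $\Omega$. The dual statement holds at a point of the wired arc; there the resulting wired arcs are joined.
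\end{lemma}

\begin{proof}
Go through the boundary vertices within distance $\eps$ of $x$ in order. For each one not yet cut off from the origin, follow the interface around its cluster. Stop as soon as an interface reaches distance $2\eps$ from $x$. A completed loop leaves free boundary behind. An interrupted one leaves a single new wired arc, namely its open side. So the resulting domain has the stated form.

By (P1) and the FKG inequality, with probability at least $c$ the following two events both occur. An open crosscut surrounds $x$ between distances $\eps$ and $2\eps$, and an open path joins one of the chosen vertices to distance $4\eps$. Then the first cluster that reaches distance $2\eps$ also reaches distance $4\eps$. Given the exploration, the new arc is connected to distance $4\eps$ with a probability that tends to zero as $\vartheta/\eps\to0$, by (P1) again. Hence $\Pp[\vartheta\ge c\eps]\ge c$.
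\end{proof}

\subsection{The action of conformal maps}\label{ss:action}

For a conformal map $\chi(z)=z+O(z^2)$ defined near $0$, put $D_\chi F=F\circ\chi-F$.

\begin{lemma}\label{lem:lower}
Let $F$ be a field of order $\beta\ge0$ and let $\chi(z)=z+O(z^{d+1})$, with $d\ge1$. Then $D_\chi F$ has order $\beta'$ for every $\beta'\in(\beta-d,\beta]$.
\end{lemma}

\begin{proof}
All quantities $M$ below are taken with exponent $\beta$. We first show that, for every $\eta>0$, there is $\eps>0$ such that
\begin{equation}\label{eq:contract}
M_{D_\zeta G}(\rho)\le\eta\,M_G(\rho)
\end{equation}
for every field $G$ of order $\beta$ on $B_{4\rho}$ and every map $\zeta(z)=z+O(z^2)$ with $|\zeta'-1|\le\eps$ on $B_{2\rho}$.

Let $\Omega\subset B_\rho$ and $r=r(\Omega)$. Represent $G$ at radius $r/4$ by Lemma~\ref{lem:represent}. This gives $|D_\zeta G(\Omega)|\le CM_G(\rho)r^{-\beta}$. If $\Omega\subset B_{2^nr}$ for a fixed $n$, then $C$ can be replaced by a quantity that tends to zero with $\eps$. Indeed, otherwise we could rescale to $r=1$ and extract sequences $\Omega$ and $\zeta\Omega$ with a common limit, in contradiction with Lemma~\ref{lem:stable}. For general $\Omega$, apply~\eqref{eq:mean} to $D_\zeta G$ with $g(z)=rz/2$. Use the improved bound on $\{N\le n\}$, and the first bound with~\eqref{eq:tail} on $\{N>n\}$. Taking $n$ large and then $\eps$ small proves~\eqref{eq:contract}.

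We have the identity $D_{\zeta\circ\zeta}F=2D_\zeta F+D_\zeta D_\zeta F$. By~\eqref{eq:contract} with $G=D_\zeta F$,
\[
M_{D_\zeta F}(\rho)\le(2-\eta)^{-1}M_{D_{\zeta\circ\zeta}F}(\rho).
\]
The $i$-th iterate of $\chi$ has derivative within $\eps$ of $1$ on $B_{8\rho}$ as long as $i\rho^d\le c(\eps,\chi)$. Starting from $\zeta=\chi$, we can therefore apply the last inequality $d\log_2(1/\rho)-O(1)$ times. This gives $M_{D_\chi F}(\rho)=O(\rho^{d\log_2(2-\eta)})$. By Lemma~\ref{lem:represent}, $D_\chi F$ has order $\beta-d\log_2(2-\eta)$. Since $\eta$ is arbitrary, the lemma follows.
\end{proof}

\section{Classification of fields and proof of Theorem~\ref{thm:op}}\label{sec:class}

We call a field \emph{primary} if $D_\chi F=0$ for all $\chi(z)=z+O(z^2)$. We will need the more general condition
\begin{equation}\label{eq:cocycle}
D_\chi F=\Re\big(\lambda\chi''(0)/2\big)\quad\text{for all such }\chi,
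\end{equation}
where $\lambda\in\C$ is fixed. Applying~\eqref{eq:cocycle} to $\chi(z)=\psi(z/\psi'(0))$, we find that on small domains
\begin{equation}\label{eq:form}
F(\Omega)=\Re(\lambda a(\Omega))+u(s,\theta),\qquad a(\Omega)=\frac{\psi''(0)}{2\psi'(0)^2},\quad s=-\log\CR(\Omega).
\end{equation}
Here $u(s,\theta)$ is the value of $F$ on the disk of radius $e^{-s}$ with the angles and type of $\Omega$.

Start from such a disk and explore the chord from $\theta_i$ for a capacity time $t$, stopping earlier if the driving function moves by a small fixed amount. The Loewner equation gives $ds=dt$ and $da=-2e^{s-\ii\theta_i}dt$. Apply optional stopping and Conjecture~\ref{conj}(b), integrate against a test function of the starting point, and differentiate at $t=0$. In the sense of distributions we obtain
\begin{equation}\label{eq:pde}
\Big(\partial_s+\frac\kappa2\partial_i^2+\kappa(\partial_i\log\mathcal Z)\partial_i+\sum_{l\ne i}\cot\tfrac{\theta_l-\theta_i}2\,\partial_l\Big)u=2e^s\Re(\lambda e^{-\ii\theta_i}).
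\end{equation}
We analyze these equations for $k=2$ in Section~\ref{ss:four} and for $k=1$ in Section~\ref{ss:two}, and conclude in Section~\ref{ss:conclude}.

\subsection{Four marked points}\label{ss:four}

The following lemma shows that the four-arm exponent does not appear.

\begin{lemma}\label{lem:four}
A field of order $\beta_2$ that vanishes on all small marked domains with $k\le1$ is zero.
\end{lemma}

\begin{proof}
The maps $D_\chi$ preserve the assumption and lower the order by at least $\frac12$. So if there is a nonzero such field, there is a nonzero primary one, $F$. Fix a type with $k=2$. By continuity of $F$, the function $u$ tends to zero as $S\to0$, locally uniformly in $s$.

Let $\nabla$ be the gradient in $\theta$. The function $S$ is a Weyl denominator, so $\sum_i\partial_i^2S=-5S$. Also $\sum_i\partial_i^2\log S=-\frac12\Sigma$, where $\Sigma=\sum_{i<l}\sin^{-2}\frac{\theta_l-\theta_i}2$. Since $\sum_i\mathcal D_i=\frac\kappa2\sum_i\partial_i^2+2\nabla\log S\cdot\nabla-\frac{6-\kappa}{2\kappa}\Sigma$, we get
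\[
S^{-\gamma}\sum_i\mathcal D_iS^\gamma=\Big(\frac\kappa4\gamma(\gamma-1)+\gamma-\frac{6-\kappa}{2\kappa}\Big)\Sigma-5\Big(\frac\kappa2\gamma^2+2\gamma\Big).
\]
The first bracket vanishes for $\gamma=2/\kappa$ and for $\gamma=1-6/\kappa$. Put
\[
v=e^{-\alpha_4s}S^{-2/\kappa}\mathcal Zu,\qquad \alpha_4=1+\frac6\kappa-\frac\kappa8>\frac54 .
\]
Summing~\eqref{eq:pde} over $i$ and using~\eqref{eq:Z} gives
\[
4\partial_sv+\mathcal Lv=0,\qquad \mathcal L=\frac\kappa2\sum_i\partial_i^2+4\nabla\log S\cdot\nabla .
\]
In particular $v$ is smooth. The operator $\mathcal L$ generates a Dyson Brownian motion on the circle. It is reversible for $S^{8/\kappa}d\theta$, and it has no collisions because $8/\kappa>1$.

The function $H=S^{1-8/\kappa}$ is an eigenfunction of $\mathcal L$, and $|v|\le Ce^{-\alpha_4s}|u|H$ by~\eqref{eq:Z}. Stop the diffusion at a fixed time or when $S$ reaches a small level. The expectation of $H$ at this time is bounded uniformly in the level, because a positive local martingale is a supermartingale. Since $u\to0$ as $S\to0$, the early stopping contributes nothing in the limit. Hence
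\begin{equation}\label{eq:semigroup}
v(s,\cdot)=e^{t\mathcal L/4}v(s+t,\cdot)\qquad(t\ge0).
\end{equation}

The mean angle $\bar\theta$ evolves as a Brownian motion independent of the relative angles. For a vector $y$ with sum zero,
\[
-\operatorname{Hess}(4\log S)(y,y)\ge\sum_{i<l}(y_i-y_l)^2=4|y|^2 .
\]
By the Bakry--\'Emery criterion~\cite{BGL14}, the motion of the relative angles has spectral gap at least $4$. As $H^2S^{8/\kappa}$ is bounded, $v(s+t,\cdot)$ has norm $O(e^{(\beta_2-\alpha_4)t})$ in $L^2(S^{8/\kappa}d\theta)$. By~\eqref{eq:semigroup}, the distance from $v(s,\cdot)$ to the functions of $\bar\theta$ is $O(e^{(\beta_2-\alpha_4-1)t})$. This tends to zero as $t\to\infty$, because $\beta_2<\frac94$. Thus $u$ is a positive function times a continuous function $v(s,\bar\theta)$.

Apply Lemma~\ref{lem:seed} to a disk with $k=1$. It gives $\E[F(\Omega')]=0$. With positive probability $\Omega'$ has two separate wired arcs, and otherwise $F(\Omega')=0$. As $\eps\to0$, the parameters $(s,\bar\theta)$ of $\Omega'$ tend to a deterministic point, which can be prescribed by scaling and rotating the disk. So $v$ can be neither positive nor negative at that point. This proves $F=0$ for separate arcs. The dual form of Lemma~\ref{lem:seed} treats joined arcs, and we reach a contradiction.
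\end{proof}

\subsection{Two marked points}\label{ss:two}

For $k\le1$, let $\vartheta\in[0,2\pi]$ be the angular length of the wired boundary.

\begin{lemma}\label{lem:two}
Let $F$ be a field of order $\beta_2$ that satisfies~\eqref{eq:cocycle}. Then $\lambda=0$, and there are $a_0,a_1\in\mathbb R$ such that on small marked domains with $k\le1$,
\begin{equation}\label{eq:energy}
F(\Omega)=a_0+a_1\CR(\Omega)^{-\iota}\cos(\vartheta/2).
\end{equation}
\end{lemma}

\begin{proof}
Averaging $F$ over dilations with a smooth density gives a field that satisfies~\eqref{eq:cocycle} with a positive multiple of $\lambda$. By approximation, we may therefore assume that $\partial_su$ exists and is continuous up to $\vartheta=0$ and $\vartheta=2\pi$. Use the coordinates $\bar\theta=(\theta_1+\theta_2)/2$ and $\vartheta=\theta_2-\theta_1$, and put $h=8/\kappa-1\in(0,1)$. Write $u=\bar u+u^\perp$, where $\bar u$ is the average over $\bar\theta$.

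Subtracting~\eqref{eq:pde} for $i=1$ from~\eqref{eq:pde} for $i=2$ gives
\[
\kappa\Big(\partial_\vartheta-\frac h2\cot\frac\vartheta2\Big)\partial_{\bar\theta}u=4e^s\sin\frac\vartheta2\ \partial_{\bar\theta}\Re(\lambda e^{-\ii\bar\theta}).
\]
Hence, for a continuous function $A(s,\bar\theta)$ with mean zero in $\bar\theta$,
\begin{equation}\label{eq:perp}
u^\perp=\sin^h\frac\vartheta2\ \Big(A(s,\bar\theta)+\frac4\kappa e^s\Re(\lambda e^{-\ii\bar\theta})\int_0^\vartheta\sin^{1-h}\frac y2\,dy\Big).
\end{equation}
Averaging~\eqref{eq:pde} over $\bar\theta$ gives
\begin{equation}\label{eq:gegen}
\partial_s\bar u+\frac\kappa2\,\varrho^{-1}\partial_\vartheta(\varrho\,\partial_\vartheta\bar u)=0,\qquad \varrho=\sin^{1-h}\frac\vartheta2 .
\end{equation}
So $\varrho\,\partial_\vartheta\bar u$ has limits at both endpoints. Let $A_0(s)$ be $2/h$ times its limit at $0$. Integrating twice, we find that as $\vartheta\to0$,
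\[
u=\bar u(s,0)+\big(A(s,\bar\theta)+A_0(s)\big)\sin^h\frac\vartheta2+O(\vartheta^2).
\]

Apply Lemma~\ref{lem:seed} to a free disk. Removing a subset of the $2\eps$-neighborhood of a boundary point changes $s$ and $a$ by $O(\eps^2)$, and $\bar\theta$ is within $O(\eps)$ of the angle of that point. Since $\E[\vartheta^h]\asymp\eps^h\gg\eps^2$, the identity $F(\Omega)=\E[F(\Omega')]$ forces $A+A_0=0$ everywhere. As $A$ has mean zero, $A=0$ and $A_0=0$.

The dual argument shows that the coefficient of $\sin^h\frac\vartheta2$ also vanishes at $\vartheta=2\pi$. The integral in~\eqref{eq:perp} is positive there, so $\lambda=0$ and $u^\perp=0$. Moreover $\varrho\,\partial_\vartheta\bar u$ vanishes at both endpoints.

With these boundary conditions, the operator $-\frac\kappa2\varrho^{-1}\partial_\vartheta\varrho\,\partial_\vartheta$ has a complete system of eigenfunctions in $L^2(\varrho\,d\vartheta)$. They are the Gegenbauer polynomials in $\cos\frac\vartheta2$, with eigenvalues
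\[
x_n=\frac\kappa8n^2+\Big(\frac\kappa4-1\Big)n,\qquad x_0=0,\quad x_1=\iota,\quad x_2=\kappa-2 .
\]
By~\eqref{eq:gegen}, the $n$-th coefficient of $\bar u(s,\cdot)$ is a constant times $e^{x_ns}$. It is also $O(e^{\beta_2s})$ as $s\to\infty$. Since $\beta_2<\kappa-2$, only $n=0$ and $n=1$ survive.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:op}}\label{ss:conclude}

\begin{proposition}\label{prop:liouville}
Let $F$ be a field on $\C$ that has order $\beta_1$, or that has order $\beta_2$ and is symmetric. Then~\eqref{eq:energy} holds for all marked domains with $k\le1$, and $F=0$ if $a_0=a_1=0$.
\end{proposition}

\begin{proof}
We argue in three stages, the first two for fields on an arbitrary disk.

A field of order less than $\min(1,\iota)$ is primary, by Lemma~\ref{lem:lower}. Its growth forces $a_1=0$ in Lemma~\ref{lem:two}. So it is constant, by Lemma~\ref{lem:four}.

Let $F$ have order $\beta_1$. By Lemma~\ref{lem:lower} and~\eqref{eq:betas}, $D_\chi F$ has order less than $\min(1,\iota)$, so it is constant. Since
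\begin{equation}\label{eq:hom}
D_{\chi\circ\zeta}F=(D_\chi F)\circ\zeta+D_\zeta F,
\end{equation}
this constant is additive under composition. It vanishes when $\chi''(0)=0$, because $\beta_1<2$. It is therefore an additive function of $\chi''(0)$, and it is continuous along the maps $z/(1-cz)$. So~\eqref{eq:cocycle} holds, and $F$ is primary by Lemma~\ref{lem:two}. By~\eqref{eq:energy} and Lemma~\ref{lem:four}, $F$ is also invariant under all rotations.

Let $F$ be symmetric and of order $\beta_2$. Then $D_\chi F$ has order $\beta_1$, so it is primary and rotation invariant. By~\eqref{eq:hom}, $\chi\mapsto D_\chi F$ is additive. By the symmetry of $F$, it is unchanged when $\chi$ is conjugated by the rotation by $\pi/2$. Compose $\chi$ with its conjugate by $z\mapsto-z$, and compose the result with its own conjugate by $z\mapsto\ii z$. This gives a map $\zeta(z)=z+O(z^4)$ with $D_\zeta F=4D_\chi F$. As $\beta_2<3$, Lemma~\ref{lem:lower} gives $D_\zeta F=0$. So $F$ is primary.

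In both cases of the proposition,~\eqref{eq:energy} now holds on small domains. For every $c>0$, the field $\Omega\mapsto F(c\Omega)-a_0-c^{-\iota}(F(\Omega)-a_0)$ vanishes by Lemma~\ref{lem:four}. This extends~\eqref{eq:energy} to all domains with $k\le1$. The last claim is Lemma~\ref{lem:four}.
\end{proof}

We return to the lattice $\Z^2$. As in Theorem~\ref{thm:op}, let $\beta=\beta_1$, or $\beta=\beta_2$ if the operator is symmetric.

\begin{proposition}\label{prop:blowup}
For every centered operator $\sigma$ in $\Lambda_r$ and all integers $r\le t\le R$,
\begin{equation}\label{eq:blowup}
t^\beta\|\sigma\|_t\le C\big(r^\beta\|\sigma\|_r+R^\beta|\Delta_R(\sigma)|\big).
\end{equation}
\end{proposition}

\begin{proof}
Suppose not. Then there are $\sigma_j,r_j,t_j,R_j$ such that $t_j$ maximizes the left-hand side over $[r_j,R_j]$, and the maximum exceeds $j$ times the bracket. The norms are monotone, so $t_j/r_j\to\infty$. Normalize $\|\sigma_j\|_{t_j}=1$ and rescale the lattice by $1/t_j$. By Lemma~\ref{lem:limit}, a subsequence converges to a field $F\ne0$ of order $\beta$, which is symmetric if the $\sigma_j$ are. Proposition~\ref{prop:liouville} applies to it.

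By~\eqref{eq:first}, $F$ tends to zero on large free boxes. So $a_0=0$. If $R_j/t_j\to\infty$, then maximality gives $|F(\Omega)|\le Cr(\Omega)^{-\beta}$ on all domains, and $a_1=0$ because $\beta>\iota$. Otherwise we may assume that $R_j/t_j\to L<\infty$. Then $\Delta_{R_j}(\sigma_j)\to0$, so $F$ takes the same value on the free and the wired box $\Lambda_L$. Again $a_1=0$. Thus $F=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:op}]
Let $\sigma$ be a centered operator in $\Lambda_r$. For large $R$, put $\alpha_R=\Delta_R(\sigma)/\Delta_R(X_r)$. By~\eqref{eq:first}, $|\alpha_R|\le C\|\sigma\|_r$. Apply~\eqref{eq:blowup} to $\sigma-\alpha_RX_r$, and let $\alpha$ be a limit point of $\alpha_R$. We obtain
\begin{equation}\label{eq:fast}
\|\sigma-\alpha X_r\|_t\le C(r/t)^\beta\|\sigma\|_r\qquad\text{for all }t\ge r .
\end{equation}
By (P3) and (P4), the right-hand side is $o(\Delta(t))$ as $t\to\infty$. The case $\sigma=\omega_e-\phi[\omega_e]$ shows that $\Delta_t(X_r)/\Delta(t)$ converges, and the limit is $\asymp1/\Delta(r)$ by (P3). Hence
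\[
\ch(\sigma):=\lim_{t\to\infty}\Delta_t(\sigma)/\Delta(t)
\]
exists for every operator, and $\ch(\sigma)=\alpha\,\ch(X_r)$ in~\eqref{eq:fast}. This gives the first bound in~\eqref{eq:op}. It also gives, by (P3),
\[
|\Delta_R(\sigma)|\le C|\ch(\sigma)|\Delta(R)+C(r/R)^\beta\|\sigma\|_r .
\]
Inserting this in~\eqref{eq:blowup} with $t=R$ gives the second bound.

Invariance of $\ch$ under the rotation is clear. For translations, monotonicity in the domain gives $\Delta(t+|x|)\le\Delta_t(\tau_x\omega_e)\le\Delta(t-|x|)$. Since $\Delta$ is non-increasing and decays polynomially, the limit $\ch(\tau_x\omega_e)$ equals $1$. For a general $\sigma$, the centered version of $\sigma-\ch(\sigma)\omega_e$ has norm $O(t^{-\beta_1})$ in $\Lambda_t$ by~\eqref{eq:op}. The same is then true of its translates, which therefore have charge zero. So $\ch(\tau_x\sigma)=\ch(\sigma)$.
\end{proof}

\end{document}
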